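\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathbb L}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sE}{\mathsf E}
\newcommand{\sF}{\mathsf F}
\newcommand{\sH}{\mathsf H}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Pos}{Pos}
\DeclareMathOperator{\Quad}{Quad}
\DeclareMathOperator{\Spin}{Spin}
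\DeclareMathOperator*{\hocolim}{hocolim}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\title{Dehn invariants for Euclidean polytopes\\
in dimension six and in the stable range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Two polytopes in $\R^n$ are \emph{scissors congruent} if one can be cut into
finitely many polytopes which, after being moved by isometries, form the other.
By a theorem of Zylev (see \cite{sah}), this happens exactly when they have the
same class in the group $\cP(E^n)$ generated by $n$-dimensional polytopes,
modulo dissection and isometry. Let $\cC_m$ be the analogous group of
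$m$-dimensional polyhedral cones, modulo the convex cones that contain a line;
thus $\cC_0=\Z$ and $\cC_2=\R/\pi\Z$. If $F$ is a face of a convex polytope $P$,
the inward directions perpendicular to $F$ form a cone $\angle(F,P)$. The
\emph{Dehn invariants} are the homomorphisms
\begin{equation}\label{intro:dehn}
D_q:\cP(E^n)\to\R\otimes_\Z\cC_{n-q},\qquad
D_q(P)=\sum_{\dim F=q}\vol_q(F)\otimes[\angle(F,P)],
\end{equation}
for $1\le q\le n$. The last one is the volume, and for $n=3$ the first is Dehn's
original invariant. The generalized form of Hilbert's third problem asks whether
the invariants \eqref{intro:dehn} determine the scissors congruence class. Sydler
\cite{syd} proved that they do for $n=3$, and Jessen \cite{jes2} deduced the case
$n=4$. To our knowledge, the question has been open for every $n\ge5$; see
\cite{sah,dup,cz}.

We settle the case $n=6$, and we settle every dimension up to multiplication by
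a cube. Precisely, Theorem \ref{thm:main} says that for polytopes $P$ and $P'$
of dimension $n\ge5$,
\begin{equation}\label{intro:main}
D_q(P)=D_q(P')\text{ for all }q
\iff
[P\times[0,1]^N]=[P'\times[0,1]^N],
\end{equation}
where $N=(n-3)/2$ if $n$ is odd and $N=(n-6)/2$ if $n$ is even. In Theorem
\ref{thm:alg} we show that one may take $N=0$ in every dimension when the
directions of the facets are algebraic. We do not know whether one may take $N=0$
for arbitrary polytopes when $n=5$ or $n\ge7$. As is usual in this problem, the
groups $\cC_m$ are taken as given; determining them is the spherical problem,
which we do not address.

The result has a consequence for the $K$-theory of nilpotent ideals. The relative
Chern character identifies the $K$-theory of a nilpotent ideal in a $\Q$-algebra
with its cyclic homology \cite{goo}. In the commutative case it respects the
eigenspaces of the Adams operations, by the theorems of Cathelineau \cite{cath}
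and Corti\~nas--Weibel \cite{cw}. For the dual numbers and $n=2m-1$, this gives
\begin{equation}\label{intro:K}
K_{n-r}(\R[\varepsilon],(\varepsilon))^{(m)}\cong\Omega^r_{\R/\Q}
\qquad(0\le r<m).
\end{equation}
Goncharov \cite{gon} predicted that the groups \eqref{intro:K} are the cohomology
of the complex obtained by iterating Dehn invariants on $\cP(E^n)$. That complex
is a direct sum of pieces on which dilation by $\lambda$ acts as $\lambda^q$.
Theorem \ref{thm:complex} shows that the pieces with $q\ge n/3$ have the predicted
cohomology. It also determines the image of $D_q$ in that range, extending Jessen's
theorem for $n=3$.

Several of our tools come from earlier work. The description of polytopes by flag
complexes is due to Dupont \cite{dup1} and Morelli \cite{mor}, building on
\cite{jt,sah}. The homological approach to Sydler's theorem is due to Dupont and Sah
\cite{ds}. Bar constructions were brought into the subject by Cathelineau
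\cite{cathbar}, and our use of Tits buildings to bound generators and relations is in
the spirit of \cite{gkr}. The idea of computing stable homology of orthogonal groups
from the functor of quadratic forms is due to Djament and Vespa \cite{dv,dj}. Our main
observation is that multiplication by an interval is a stabilization of this kind,
so that the stable problem can be solved on indecomposables.

The contents are as follows. Section \ref{sec:flag} proves a connectivity statement
for flag complexes. In Section \ref{sec:bar} we express the algebra of polytopes as a
bar construction and deduce that it is quadratic. Section \ref{sec:forms} computes the
effect of setting the interval equal to $1$, using the monoid of semidefinite forms.
Section \ref{sec:main} contains the proof of \eqref{intro:main}, followed by the
results on the Dehn complex and on algebraic polytopes.

\subsection*{Notation}
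We write $k$ for a real closed subfield of $\R$. Whenever polytopes are involved,
$k=\R$; the only other case we need is $k=\overline\Q\cap\R$, in \ref{subsec:alg}.
Polytopes are convex, and all statements extend to finite unions by additivity.
We put $\Omega^r=\Omega^r_{\R/\Q}$.

Complexes are homological, and a complex is \emph{connective} if it has no homology in
negative degrees. We work in derived $\infty$-categories of $k$-vector spaces and of
functors to $k$-vector spaces \cite{lur}. \emph{Algebra} means commutative algebra,
and all tensor products over algebras are derived. Since $\Q\subset k$, algebras may
be modelled by commutative differential graded algebras.

If $B$ is an ordinary augmented algebra with augmentation ideal $I$, we put
$\ind(B)=I/I^2$. The derived functor of $\ind$ is written $\LL$; thus $\LL(B)$ is the
fibre of the cotangent complex at the augmentation. We use three standard properties.
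The functor $\LL$ preserves pushouts. It commutes with symmetric monoidal functors that
preserve colimits. Finally, $H_0\LL(B)=\ind(H_0B)$ if $B$ is connective.

\numberwithin{equation}{subsection}

\section{Flag complexes}\label{sec:flag}

\subsection{Coefficients depending on the quotient}
Let $V$ be a $k$-vector space of dimension $n$, and let $F$ be a covariant functor
from the poset of subspaces of $V$ to vector spaces. Put
\[
M_p(V;F)=\bigoplus_{U_0\subsetneq\dots\subsetneq U_p=V}F(U_0).
\]
The boundary is the alternating sum of the maps that omit $U_i$, for $0\le i<p$.
The complex $M(V;F)$ is exact in $F$ and vanishes above degree $n$. If $F$ is constant
and $n>0$, it is acyclic, because $U_0=0$ is allowed. Let $\delta$ be the functor with
$\delta(0)=k$ and all other values zero. Then $M(V;\delta)$ is a shift of the augmented
chain complex of the Tits building. By the Solomon--Tits theorem, its only homology is
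the Steinberg module $\St(V)$, in degree $n$.

Write $\cV$ for the category of finite-dimensional $k$-vector spaces and all linear
maps. Functors on $\cV$ are not assumed to be additive. Every functor from $\cV$ to
vector spaces has a resolution by direct sums of the functors
$P_W=k[\Hom(W,-)]$.

\begin{lem}\label{lem:quot}
Let $G$ be a functor from $\cV$ to vector spaces. Then $M(V;G(V/-))$ has homology only
in degree $n$.
\end{lem}

\begin{proof}
We have to show that there is no homology below degree $n$, so we may assume that
$n>0$ and $G=P_W$. Then the complex is the augmented chain complex, shifted by one, of
the poset of pairs $(U,f)$ with $U\subsetneq V$ and $f:W\to V/U$. Send $(U,f)$ to
$\{(\lambda,\lambda f):\lambda\in(V/U)^*\}$. This identifies the opposite poset with the
poset $X$ of nonzero subspaces of $V^*\oplus W^*$ that meet $W^*$ trivially. We need
$\tilde H_i(X)=0$ for $i<n-1$.

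Let $X'\subset X$ consist of the subspaces of dimension less than $n$. One obtains $X$
from $X'$ by coning off Tits buildings of $n$-dimensional spaces. Hence
$\tilde H_i(X')\to\tilde H_i(X)$ is onto for $i<n-1$. Given finitely many $Y\in X'$,
choose a line $L\in X$ whose projection to $V^*$ lies in none of the projections of the
$Y$; this is possible because $k$ is infinite. Then $Y+L\in X$, and the inclusions
$Y\subset Y+L\supset L$ contract the given finite subposet inside $X$. So the map
$\tilde H_i(X')\to\tilde H_i(X)$ is also zero.
\end{proof}

\subsection{Exterior powers}

\begin{cor}\label{cor:ext}
The complex $M(V;\Lambda^q)$ has no homology outside degree $n-q$.
\end{cor}

\begin{proof}
It vanishes above degree $n-q$, since $\Lambda^qU_0=0$ when $\dim U_0<q$.
Apply Lemma \ref{lem:quot} to the last $q+1$ terms of the exact Koszul complex
\[
0\to\Lambda^qU\to\Lambda^qV\to\Lambda^{q-1}V\otimes V/U\to\dots\to\Sym^q(V/U)\to0.
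\]
It follows that there is no homology below degree $n-q$.
\end{proof}

\section{The algebra of polytopes as a bar construction}\label{sec:bar}

\subsection{Functors of Euclidean spaces}
Let $\cE$ be the groupoid of finite-dimensional positive definite inner product spaces
over $k$. Functors from $\cE$ to complexes have the convolution product
\[
(F\otimes G)(V)=\bigoplus_{U\subset V}F(U)\otimes G(U^\perp).
\]
It is exact in each variable. Its unit $\one$ has the value $k$ at $V=0$ and vanishes
elsewhere.

\begin{defn}
Let $\cA(V)=\bigoplus_j\Lambda^jV$, with $\Lambda^jV$ in homological degree $-j$. The
wedge product makes $\cA$ an algebra. We say that $\Lambda^jV$ has \emph{codimension}
$j$ and \emph{weight} $q=\dim V-j$. Weights are written as superscripts and codimensions
as subscripts.

Let $\cN=\cA^0$ and $\cZ=\cA_0$. Thus $\cN(V)$ is the line $\det V$, in degree
$-\dim V$, and $\cZ(V)=k$. These subalgebras, like $\cA$, are augmented by projection to
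$V=0$. We define bigraded algebras
\[
\cT=\cA\otimes_\cN\one,\qquad \cS=\one\otimes_\cN\one,
\]
and represent them by normalized bar constructions, with the shuffle product.
\end{defn}

\begin{lem}\label{lem:bar}
\textup{(a)} The algebras $\cT$ and $\cS$ have homology only in degree $0$.

\textup{(b)} The weight $q$ part of $\one\otimes_\cT\one$ has no homology below
degree $q$.
\end{lem}

\begin{proof}
Let $\dim V=n$. The complex $\cT(V)$ is the sum, over the flags
$U_0\subsetneq\dots\subsetneq U_p=V$, of the terms
\[
\cA(U_0)\otimes\cN(W_1)\otimes\dots\otimes\cN(W_p)[p],
\qquad W_i=U_i\cap U_{i-1}^\perp.
\]
Contraction gives isomorphisms $\Lambda^qU\otimes\det U\cong\Lambda^{\dim U-q}U$.
Under them, multiplication by $\det W$ becomes the inclusion
$\Lambda^qU\subset\Lambda^q(U\oplus W)$. Therefore
\begin{equation}\label{eq:TM}
\begin{aligned}
\cT^q(V)&\cong M(V;\Lambda^q)\otimes\det V\,[q-n],\\
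\cS(V)&\cong M(V;\delta)\otimes\det V\,[-n],
\end{aligned}
\end{equation}
and (a) follows from Corollary \ref{cor:ext} and the Solomon--Tits theorem.

Put $\cB=\one\otimes_\cA\one$. Since $\cA(U)\otimes\cA(U^\perp)\to\cA(V)$ is an
isomorphism, we have $\cB(V)\cong M(V;\delta)\otimes\cA(V)$. So the homology of
$\cB^q(V)$ lies in degree $n-(n-q)=q$. Because pushouts commute with one another,
$\one\otimes_\cT\one\simeq\cB\otimes_\cS\one$. As $\cS$ is connective and has weight
$0$, this proves (b).
\end{proof}

The next lemma applies both to algebras in complexes and to algebras in functors
on $\cE$.

\begin{lem}\label{lem:tor}
Let $B$ be a connective algebra, graded by weights $q\ge0$, with $B^0\simeq\one$.
Suppose that $(\one\otimes_B\one)^q$ has no homology below degree $q$, for every $q$.
Then $\Tor_i^{H_0B}(\one,\one)$ lies in weights at most $i$, for $i=1,2$.
\end{lem}

\begin{proof}
The fibre of $B\to H_0B$ has homology in degrees $\ge1$. So the fibre of the induced map
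of bar constructions has homology in degrees $\ge2$. Hence
$H_i(\one\otimes_B\one)\to\Tor_i^{H_0B}(\one,\one)$ is onto for $i\le2$.
\end{proof}

Since $\cT^0=\cN\otimes_\cN\one\simeq\one$, these two lemmas show that the algebra
$H_0\cT$ is generated by its part of weight $1$.

\subsection{Comparison with polytopes and cones}
Now let $k=\R$. The bar complex $\cT(V)$ vanishes in positive degrees. In degree $0$ it
is spanned by symbols $U[\nu_1|\dots|\nu_j]$, where $U\subset V$ stands for
$1\in\Lambda^0U$ and the $\nu_i$ form an orthonormal basis of $U^\perp$. These symbols
are odd in each $\nu_i$, and their shuffle product involves no signs.

Let $P$ be a polytope of full dimension in $V$, and write $U_F$ for the subspace
parallel to a face $F$. Put
\begin{equation}\label{eq:h}
h(P)=\sum_{F_0\subset\dots\subset F_j=P}\vol(F_0)\;U_{F_0}[\nu_1|\dots|\nu_j].
\end{equation}
Here $j$ is arbitrary, $F_{i-1}$ is a facet of $F_i$ with inner unit normal $\nu_i$, and
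a point has volume $1$.

The chain $h(P)$ is a cycle. Indeed, the first face of the bar differential vanishes by
Minkowski's relation $\sum_{F_0\subset F_1}\vol(F_0)\nu_1=0$. The other faces vanish
because there are two choices of $F_i$ between $F_{i-1}$ and $F_{i+1}$, and they give
opposite values of $\nu_i\wedge\nu_{i+1}$. In particular the weight $0$ part of $h(P)$
is zero when $V\ne0$. Flags of faces of an orthogonal product are shuffles of flags of
faces of the factors, so
\begin{equation}\label{eq:mult}
h(P\times P')=h(P)\,h(P').
\end{equation}

Let $\cP_{\rm tr}(V)$ be the group of polytopes in $V$ modulo dissection and
translation. The following result is essentially due to Dupont \cite{dup1} and Morelli
\cite{mor}. We include a proof of the form we need.

\begin{prop}\label{prop:h}
If $V\neq0$, then $h$ induces an $O(V)$-equivariant isomorphism
$\cP_{\rm tr}(V)\cong H_0\cT(V)$.
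\end{prop}

\begin{proof}
The coefficients of \eqref{eq:h} are the Hadwiger invariants of $P$. These are additive,
and they separate the elements of $\cP_{\rm tr}(V)$, by the theorem of Jessen--Thorup
\cite{jt} and Sah \cite{sah}. So $h$ is well defined and injective.

Dilation by $\lambda>0$ multiplies the weight $q$ part of $h(P)$ by $\lambda^q$. Take
finite differences in $\lambda$ and use descending induction on $q$. This shows that the
image of $h$ is a weight-graded real subspace. In view of \eqref{eq:mult}, and because
$H_0\cT$ is generated in weight $1$, it remains to show that the elements $h(P)^1$ span
$H_0\cT^1(V)$. Consider the maps
\[
H_nM(V;\R[V/-])\to H_nM(V;V/-)\to H_{n-1}M(V;\Lambda^1).
\]
The first is onto, by Lemma \ref{lem:quot} for the functor $X\mapsto\ker(\R[X]\to X)$.
The second is the connecting map of $0\to U\to V\to V/U\to0$. It is bijective because
constant coefficients are acyclic.

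The left-hand group is the top homology of the affine Tits building. It is spanned by the
fundamental cycles of simplices $P$, that is, by the signed sums of their complete flags
of faces \cite[Ch.~2]{dup}. The composite replaces the two vertices of each edge by their
difference. Under \eqref{eq:TM}, the result is $\pm h(P)^1$.
\end{proof}

For a pointed cone $C$ of full dimension $m$ in $V$, define
$s(C)=\sum[\nu_1|\dots|\nu_m]\in\cS(V)$ in the same way, summing over complete flags of
faces. If $C$ is simplicial, this is an apartment class. It is classical that $s$
identifies $H_0\cS(V)=\St(V)\otimes\det V$ with the real vector space of cones in $V$,
modulo dissection and cones containing a line; see \cite{dup}.

The projection $\cA\to\cZ$ is a map of algebras, and on $\cN$ it is the augmentation. So
it induces a map of algebras $\cT\to\cZ\otimes\cS$. Directly from \eqref{eq:h}, this map
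is given by
\begin{equation}\label{eq:dehn}
h(P)\mapsto\sum_F\vol(F)\;U_F\otimes s(\angle(F,P)).
\end{equation}

\subsection{Passage to coinvariants}\label{subsec:coinv}
For a functor $F$ on $\cE$, put
\[
\Gamma(F)=\hocolim_\cE F=\bigoplus_{n\ge0}C_*(O(n,k);F(k^n)),
\]
where the orthogonal groups are discrete. The functor $\Gamma$ preserves colimits and
connectivity. It is symmetric monoidal, by Shapiro's lemma and the K\"unneth formula.
Write $A$, $N$, $Z$, $T$ and $S$ for the images of $\cA$, $\cN$, $\cZ$, $\cT$ and $\cS$
under $\Gamma$. Then
\[
T=A\otimes_Nk,\qquad S=k\otimes_Nk,
\]
and the algebras $Z$, $T$ and $S$ are connective. Moreover $H_0Z=k[t]$, with $t$ of
weight $1$.

For $k=\R$, the previous subsection gives
\[
\sE:=H_0T=\R\oplus\bigoplus_{n\ge1}\cP(E^n),\qquad
\sH:=H_0S=\bigoplus_{j\ge0}\R\otimes_\Z\cC_j.
\]
The product is the orthogonal product, and $t\in\sE^1_0$ is the unit interval. We have
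$\cP(E^n)=\bigoplus_{q=1}^n\sE^q_{n-q}$ and $\sE^q_0=\R t^q$. The isometry $-1$ acts in
codimension $j$ by $(-1)^j$, so $\sE_j=\sH_j=0$ for odd $j$. Setting $t=1$ in
\eqref{eq:dehn}, we obtain a homomorphism of $\R$-algebras
\begin{equation}\label{eq:D}
D:\sE\to\sH,\qquad D(t)=1.
\end{equation}
The invariant $D_q$ of \eqref{intro:dehn} is the projection onto $\sE^q$, followed
by $D$.

\begin{prop}\label{prop:quad}
We have $\sE=\Sym(\sE^1)/(R)$, where $R$ is the kernel of $\Sym^2(\sE^1)\to\sE^2$.
\end{prop}

\begin{proof}
Since $\R\otimes_T\R=\Gamma(\one\otimes_\cT\one)$, Lemma \ref{lem:bar}(b) shows that
Lemma \ref{lem:tor} applies to $T$. The groups $\Tor_1$ and $\Tor_2$ of the connected
graded algebra $\sE$ are its spaces of minimal generators and minimal relations as an
associative algebra. So $\sE$ is generated in weight $1$, with relations in weight $2$.
\end{proof}

\section{Semidefinite forms}\label{sec:forms}

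Let $k_1$ denote $k$, made into a $Z$-algebra by $Z\to k[t]\to k$, $t\mapsto1$. Put
$\bar A=A\otimes_Zk_1$. This algebra is still graded by codimension, and $\bar A_0=k$, so
it is augmented. In this section we compute $\LL(\bar A)$.

\subsection{A model for $\bar A$}
For $W\in\cV$, let $\Quad(W)$ be the additive group of quadratic forms on $W$, and let
$\Pos(W)$ be the submonoid of positive semidefinite forms. Let $\cJ$ be the category of
pairs $(W,g)$ with $g\in\Pos(W)$. Its morphisms are all linear maps that preserve the
forms. It is symmetric monoidal under orthogonal sum, it contains $\cE$, and it has an
initial object.

Let $F$ be a functor from $\cV$ to complexes. The inclusions of orthogonal summands make
$F$ a module over the constant functor $k$, both on $\cE$ and on $\cJ$. Since
$\hocolim_\cJ k=k$, the inclusion $\cE\subset\cJ$ induces a natural map
\begin{equation}\label{eq:compare}
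\Gamma(F)\otimes_Zk_1\to\hocolim_\cJ F.
\end{equation}
Let $\Lambda$ be the functor $W\mapsto\bigoplus_j\Lambda^jW[-j]$ on $\cV$. It is
symmetric monoidal for $\oplus$, and it restricts to $\cA$. Hence \eqref{eq:compare} is a
map of algebras for $F=\Lambda$.

\begin{lem}\label{lem:compare}
The map \eqref{eq:compare} is an equivalence. In particular,
$\bar A\simeq\hocolim_\cJ\Lambda$ as graded algebras.
\end{lem}

\begin{proof}
Both sides preserve colimits in $F$, so we may take $F=P_W$. Sort the linear maps from $W$
according to the form $g\in\Pos(W)$ that they induce. On $\cJ$, this writes $P_W$ as the
sum of the functors represented by the objects $(W,g)$. So the right side is $k[\Pos(W)]$.

Now let $V$ be positive definite. A linear map $W\to V$ inducing $g$ is the same as an
isometric embedding of $W_g=W/\operatorname{rad}(g)$ in $V$. Hence on $\cE$ we have
\[
P_W\cong\bigoplus_{g\in\Pos(W)}k[\Iso(W_g,-)]\otimes\cZ
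\]
as $\cZ$-modules. Since $\Gamma(k[\Iso(W_g,-)])=k$, the left side is also $k[\Pos(W)]$,
and the map is the identity.
\end{proof}

\subsection{The indecomposables of $\bar A$}

\begin{prop}\label{prop:L}
The complex $\LL(\bar A)_j$ is acyclic for $j\neq2$.
\end{prop}

\begin{proof}
Consider contravariant functors from $\cV$ to complexes, with the pointwise tensor product.
Because $\oplus$ is the categorical product in $\cV$, this is also their convolution
product, and $y(W)=k[\Hom(-,W)]$ is symmetric monoidal. By the universal property of
convolution \cite[4.8.1]{lur}, $\Lambda$ extends along $y$ to a symmetric monoidal functor
that preserves colimits, namely the derived coend
\[
\Psi(G)=G\otimes_\cV\Lambda.
\]
Now $\cJ$ is the category of elements of the presheaf $\Pos$, so
$\hocolim_\cJ y=k[\Pos]$. The product induced by orthogonal sum is that of the monoid
algebra, since $(f,f')^*(g\perp g')=f^*g+f'^*g'$. Lemma \ref{lem:compare} therefore gives
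$\bar A\simeq\Psi(k[\Pos])$. The augmentation $[g]\mapsto1$ induces the unique graded
augmentation of $\bar A$. Hence
\[
\LL(\bar A)\simeq\Psi\bigl(\LL(k[\Pos])\bigr).
\]

The inner term is computed pointwise. The group completion of $\Pos(W)$ is $\Quad(W)$. So
$k[\Quad(W)]$ is a localization of $k[\Pos(W)]$ through which the augmentation factors, and
the two algebras have the same $\LL$. As $\Quad(W)$ is torsion free, its group algebra is a
filtered colimit of Laurent polynomial rings. Thus $\LL(k[\Pos])$ is the functor
$k\otimes_\Z\Quad$, placed in degree $0$, and
\[
\LL(\bar A)_j\simeq(k\otimes_\Z\Quad)\otimes_\cV\Lambda^j\,[-j].
\]
Multiplication by $2$ is a natural endomorphism of the identity functor of $\cV$. It acts on
the homology of this coend through either factor, with the same result. On the first factor
it acts by $4$, and on the second by $2^j$. So the homology vanishes unless $j=2$.
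\end{proof}

\section{Completeness of the Dehn invariants}\label{sec:main}

Here we prove \eqref{intro:main}. We take $k=\R$ until \ref{subsec:alg}. We need two
classical results. The first is the theorem of Sydler \cite{syd} and Jessen \cite{jes1}
that the sequence
\begin{equation}\label{eq:sydler}
0\to\sE^1_2\xrightarrow{D}\sH_2=\R\otimes_\Z\R/\pi\Z\xrightarrow{J}\Omega^1\to0
\end{equation}
is exact, where $J(\ell\otimes\theta)=\ell\,d(\cos\theta)/\sin\theta$.

The second is Sah's theorem \cite{sah} that $\sH$ is a Hopf algebra, with coproduct
$\Delta[C]=\sum_G[G]\otimes[\angle(G,C)]$, summed over the faces $G$ of a pointed cone $C$.
A connected graded commutative Hopf algebra in characteristic zero is polynomial. So any
homogeneous lift of a basis of $\ind(\sH)$ is a set of polynomial generators of $\sH$.

\subsection{Multiplication by the interval}

\begin{prop}\label{prop:stab}
Multiplication by $t$ is an isomorphism $\sE^q_{2r}\to\sE^{q+1}_{2r}$ for $q\ge r$.
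\end{prop}

\begin{proof}
Write $\sE=Y/(R)$ with $Y=\Sym(\sE^1)$, as in Proposition \ref{prop:quad}. Apart from $t$,
the generators have codimension at least $2$. So a monomial of codimension $2r$ has at most
$r$ factors other than $t$. Hence $t:Y^q_{2r}\to Y^{q+1}_{2r}$ is bijective for $q\ge r$.

Next, $Y^2_0=\R t^2$ and $Y^2_2=t\,\sE^1_2$. Both inject into $\sH$, by \eqref{eq:D} and
\eqref{eq:sydler}. So $R_0=R_2=0$, and the part of the ideal $(R)$ in $Y^{q+1}_{2r}$ is
\[
\sum_{2\le s\le r}R_{2s}\cdot Y^{q-1}_{2r-2s}.
\]
If $q\ge r$, then $q-2\ge r-s$ in each term, so that
$Y^{q-1}_{2r-2s}=t\,Y^{q-2}_{2r-2s}$. Thus $t$ also maps the part of $(R)$ in $Y^q_{2r}$
onto the part in $Y^{q+1}_{2r}$.
\end{proof}

Put $\bar\sE=\sE/(t-1)$, graded by codimension. Then $\bar\sE_j$ is the colimit of the
spaces $\sE^q_j$ under multiplication by $t$. Hence
\begin{equation}\label{eq:stable}
\sE^q_{2r}\cong\bar\sE_{2r}\qquad\text{for }q\ge r.
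\end{equation}

\subsection{Main theorem}

\begin{thm}\label{thm:stable}
The map $D:\bar\sE\to\sH$ is injective. If $\sF$ is its image and $\sigma$ is a linear
section of $J$, then multiplication gives an isomorphism
$\sF\otimes\Sym(\sigma\Omega^1)\cong\sH$.
\end{thm}

\begin{proof}
Put $\bar T=T\otimes_Z\R_1$. This algebra is connective, and $H_0\bar T=\bar\sE$. We also
have $\bar T\simeq\bar A\otimes_N\R$, and therefore
\[
\R\otimes_{\bar A}\bar T\simeq\R\otimes_N\R=S.
\]
The resulting map $\bar T\to S$ is induced by $\cA\to\cZ$ and $t\mapsto1$, so on $H_0$ it
is $D$. Applying $\LL$ to this pushout gives a cofibre sequence
\[
\LL(\bar A)\to\LL(\bar T)\to\LL(S).
\]
By Proposition \ref{prop:L}, $\ind(\bar\sE)_j\to\ind(\sH)_j$ is an isomorphism for $j\ne2$.
For $j=2$ there are no decomposables, and by \eqref{eq:stable} the map is the injection of
\eqref{eq:sydler}, whose cokernel is $\Omega^1$.

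Choose homogeneous elements $x_i\in\bar\sE$ lifting a basis of $\ind(\bar\sE)$. They
generate $\bar\sE$. The elements $D(x_i)$, together with a basis of $\sigma\Omega^1$, lift a
basis of $\ind(\sH)$, so they are polynomial generators of $\sH$. Both assertions follow.
\end{proof}

\begin{thm}\label{thm:main}
Let $P$ and $P'$ be polytopes of dimension $n\ge5$. Put $N=(n-3)/2$ if $n$ is odd, and
$N=(n-6)/2$ if $n$ is even. Then $P\times[0,1]^N$ and $P'\times[0,1]^N$ are scissors
congruent if and only if $D_q(P)=D_q(P')$ for $1\le q\le n$.

In particular, two polytopes in $\R^6$ are scissors congruent if and only if they have the
same volume and the same invariants $D_2$ and $D_4$.
\end{thm}

\begin{proof}
The condition is necessary because $D_{q+N}(t^Nx)=D_q(x)$. Conversely, suppose that it holds,
and write $[P]-[P']=\sum x_q$ with $x_q\in\sE^q_{2r}$, $q+2r=n$ and $q\ge1$. Then
$D(t^Nx_q)=D(x_q)=0$. If $n$ is odd, then $r\le(n-1)/2\le q+N$. If $n$ is even, then $q\ge2$
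and $r\le(n-2)/2\le q+N$. In both cases $D$ is injective on $\sE^{q+N}_{2r}$, by
\eqref{eq:stable} and Theorem \ref{thm:stable}. So $t^N[P]=t^N[P']$, and Zylev's theorem
finishes the proof.
\end{proof}

\subsection{The Dehn complex}
The formula $[P]\mapsto\sum_G[G]\otimes[\angle(G,P)]$, summed over the faces of positive
dimension, makes $\bigoplus_{n\ge1}\cP(E^n)$ a right comodule over $\sH$ \cite{sah}. The
coaction commutes with dilations, so each $\sE^q$ is a subcomodule. The \emph{Dehn complex} is
its normalized cobar complex
\[
\cP(E^n)\to\bigoplus_{a+b=n}\cP(E^a)\otimes\cC_b\to
\bigoplus_{a+b+c=n}\cP(E^a)\otimes\cC_b\otimes\cC_c\to\cdots,
\]
where all indices are positive and $\cP(E^n)$ has cohomological degree $0$.

Extend $J$ to $\sH$ by zero outside codimension $2$, and put
\[
\nabla=(J\otimes1)\Delta:\sH\to\Omega^1\otimes_\R\sH.
\]
Extend $\nabla$ to $\Omega^*\otimes_\R\sH$ by $\omega\otimes x\mapsto(\nabla x)\wedge\omega$.

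\begin{thm}\label{thm:complex}
Let $n=q+2r$, with $q\ge1$ and $q\ge r\ge0$.

\textup{(a)} There is an exact sequence
\[
0\to\sE^q_{2r}\xrightarrow{D_q}\R\otimes\cC_{2r}\xrightarrow{\nabla}
\Omega^1\otimes\cC_{2r-2}\xrightarrow{\nabla}\cdots\xrightarrow{\nabla}\Omega^r\to0.
\]

\textup{(b)} The weight $q$ part of the Dehn complex of $\cP(E^n)$ has cohomology $\Omega^r$
in degree $r$, and no other cohomology.
\end{thm}

\begin{proof}
The faces of $\angle(F,P)$ are the cones $\angle(F,G)$ with $G\supset F$, and the angle at such
a face is $\angle(G,P)$. Hence $D:\sE^q\to\sH$ is a map of comodules. In particular
$\Delta(\sF)\subset\sF\otimes\sH$.

Since $J$ vanishes on $1$ and on decomposables, $\nabla$ is a derivation. It vanishes on $\sF$
because $J$ does, and $\nabla(\sigma\omega)=\omega\otimes1$. By Theorem \ref{thm:stable},
$(\Omega^*\otimes_\R\sH,\nabla)$ is therefore the de Rham complex of the polynomial algebra
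$\sH$ over $\sF$. So it is a resolution of $\sF$. Give $\Omega^i$ codimension $2i$. The part of
codimension $2r$ is then the sequence in (a), by \eqref{eq:stable}.

By coassociativity, this is a resolution by cofree right $\sH$-comodules. So the cobar complex
of $\sF$ has the same cohomology as the complex of coinvariants of the resolution, which is
$\Omega^*$ with zero differential. The cobar complex in codimension $2r$ involves only the
spaces $\sF_{2s}$ with $s\le r$. These equal $\sE^q_{2s}$ by \eqref{eq:stable}, which proves (b).
\end{proof}

\begin{rem}
For $n=2m-1$, the group in (b) is the group \eqref{intro:K}, as Goncharov predicted. For $n=6$,
part (a) applies to all weights and gives
\[
\cP(E^6)\cong\R\oplus\ker(\R\otimes\cC_2\to\Omega^1)\oplus
\ker(\R\otimes\cC_4\to\Omega^1\otimes\cC_2).
\]
\end{rem}

\subsection{Algebraic polytopes}\label{subsec:alg}
Finally, let $k=\overline\Q\cap\R$. Over this field no stabilization is needed, thanks to the
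following theorem \cite[Ch.~XIII, \S3]{bw}; see also \cite{bfg}. Let $G$ be a simply connected,
absolutely almost simple, anisotropic group over a number field $K$, and let $W$ be a
finite-dimensional representation of $G_\infty=G(K\otimes_\Q\R)$. Then
\begin{equation}\label{eq:borel}
H^*(G(K);W)\cong H^*_{\rm cont}(G_\infty;W).
\end{equation}

\begin{lem}\label{lem:alg}
We have $H_*(O(n,k);\Lambda^jk^n)=0$ for $0<j<n$.
\end{lem}

\begin{proof}
If $n=2$, the central element $-1$ acts by $-1$. Let $n\ge3$, and let $G$ be the spin group of
$\sum x_i^2$ over a number field $K\subset k$. The inclusion $K\subset\R$ gives a compact factor
of $G_\infty$, so $G$ is anisotropic. The representation $W=\Lambda^j\mathbb C^n$ of this factor
has no invariants, so the right side of \eqref{eq:borel} is zero. For $n=4$ we apply
\eqref{eq:borel} to the two simple factors of $G$ and use the K\"unneth formula.

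By duality, $H_*(G(K);\Lambda^jk^n)=0$. Passing to the colimit over $K$ gives the same for
$\Spin(n,k)$. This group maps to $O(n,k)$ with finite kernel and image of index $2$, and the
lemma follows.
\end{proof}

\begin{thm}\label{thm:alg}
Let $P$ and $P'$ be $n$-dimensional polytopes in $\R^n$ whose facets are parallel to hyperplanes
defined over $\overline\Q\cap\R$. Then $P$ and $P'$ are scissors congruent if and only if
$D_q(P)=D_q(P')$ for $1\le q\le n$.
\end{thm}

\begin{proof}
Mark the constructions of \ref{subsec:coinv} over $k$ with a subscript $k$. By Lemma
\ref{lem:alg}, $A_k^q\to Z_k^q$ is an equivalence of $N_k$-modules for $q\ge1$. Tensoring with
$k$ over $N_k$, we find that $D:H_0T_k^q\to H_0S_k$ is an isomorphism.

The cycles $h(P)$ and $h(P')$ are supported on flags defined over $k$. So each weight component
of $[P]-[P']$ comes from $\R\otimes_kH_0T_k^q$. It therefore suffices to show that
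$\R\otimes_kH_0S_k\to\sH$ is injective.

This map is obtained by tensoring with $\R$ from the corresponding map on twisted coinvariants of
integral Steinberg modules. Suppose that an integral class $x$ defined over $k$ vanishes over
$\R$. Then $x$ is a finite sum of terms $\pm(\det(g)\,ga-a)$, with $g$ orthogonal and $a$ the
apartment class of a real basis. This identity follows from finitely many coincidences among
subspaces spanned by the vectors involved. It is thus guaranteed by a finite system of polynomial
equations and inequations over $k$. Since $k$ is real closed, Tarski's theorem provides a solution
in $k$. Hence $x$ already vanishes over $k$.
\end{proof}

\end{document}
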